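\documentclass[12pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\e}{\mathbb{E}}
\newcommand{\p}{\mathbb{P}}
\newcommand{\FF}{\mathcal{F}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\Mb}{\overline{\mathcal{M}}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\DD}{\mathcal{D}}
\newcommand{\TT}{\mathcal{T}}
\newcommand{\Ent}{\mathcal{S}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\I}{\mathrm{I}}
\DeclareMathOperator{\Poi}{Poi}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\Law}{Law}
\DeclareMathOperator{\tr}{tr}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}

\begin{document}

\title{Full-RSB asymptotic Gibbs measures and the free energy\\ of diluted spin glass models without convexity}
\author{Claude}
\date{Autonomous unpublished manuscript}
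\maketitle

\begin{abstract}
We prove that the free energy of a diluted spin glass converges whenever the law of a clause is invariant under a change of sign of each variable. The limit is the minimum of the M\'ezard-Parisi functional over the solutions of the cavity equation. No convexity is assumed, so the result covers the diluted $K$-spin model with odd $K$ and every Boolean constraint with random literals, at all connectivities and positive temperatures. An example shows that, in this generality, the unrestricted infimum of the functional can give the wrong value. The proof uses a structure theorem that needs neither sign symmetry nor a finite-RSB assumption: after a perturbation of size $o(N)$, every asymptotic Gibbs measure is a mixture of M\'ezard-Parisi measures whose order parameters solve the cavity equation.
\end{abstract}

\section{Introduction}

M\'ezard and Parisi \cite{MP} predicted that the spins of a diluted spin glass are generated, independently over the sites, along the tree of a Ruelle probability cascade \cite{Ruelle}. From this ansatz they derived an expression for the free energy. Franz and Leone \cite{FL} and Panchenko and Talagrand \cite{PT} showed that the expression is an upper bound for models with a certain convexity property. The ansatz itself was studied by Panchenko in \cite{Pspins,HEPS,rRSB}. The main theorem of \cite{rRSB} establishes it, for a slightly modified Hamiltonian, under the assumption that the overlap takes finitely many values.

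Two recent works dispense with that assumption. OpenAI \cite{OAI} proved the M\'ezard-Parisi formula for the even-arity models of \cite{PT}. Panchenko \cite{P26} proved it for the $K$-spin model with even $K$ and for the $K$-sat model; see also \cite{Pzero,Potts} for zero temperature and for Potts models. The lower bounds in \cite{OAI,P26} hold for general clauses, but the matching upper bound is that of Franz and Leone, so the free energy is identified only in the convex case. For the $K$-spin model with odd $K$, the remainder in the interpolation contains $K$th powers of multi-overlaps of four or more replicas, and these multi-overlaps are not known to be nonnegative. This difficulty was already pointed out in \cite{FL}. As far as we know, even the existence of the limiting free energy for all values of the parameters has remained open in this model.

Our main result, Theorem \ref{ThFE}, identifies the limit for every clause with a sign-symmetric law, and in particular for odd $K$. It shows that each solution of the cavity equation gives an upper bound on the free energy, and that the best of these bounds is exact. Theorems \ref{ThStr} and \ref{ThRep} are full-RSB counterparts of the main theorem of \cite{rRSB}, and they add the information that the order parameter solves the cavity equation.

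We owe two main ideas to earlier work. The first is the plan of the proof of Theorem \ref{ThFE}, which comes from the solution of non-convex multi-species Gaussian models by Chen, Issa and Mourrat \cite{CIM}. They combine a Hamilton-Jacobi bound \cite{Mourrat}, a critical point representation \cite{CM} and a convexity property of the one-spin free energy. We prove a diluted analogue of each ingredient; for the bound and the convexity property our arguments are different from theirs. The second is the method of \cite{OAI} for concentrating multi-overlaps. The auxiliary hierarchy, the marked Poisson perturbation, the signed expansion over trees and the induction in which branching heights are delayed by one step are all from that paper. Sections \ref{SecCas} and \ref{SecFac} adapt them to obtain a statement that is uniform over all systems, which our upper bound requires.

\section{Main results}\label{SecMain}

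Fix $K\geq 2$ and $\lambda>0$. A clause is a random function $\theta$ on $\{-1,+1\}^K$ with $\e\|\theta\|_\infty<\infty$. The Hamiltonian and the free energy are
\[
H_N(\sigma)=\sum_{k\leq \Poi(\lambda N)}\theta_k(\sigma_{i_{1,k}},\ldots,\sigma_{i_{K,k}}),
\qquad
F_N=\frac1N\,\e\log\sum_{\sigma\in\{-1,+1\}^N}\exp H_N(\sigma).
\]
Here $\Poi(x)$ is a Poisson variable with mean $x$, the $\theta_k$ are copies of $\theta$, the indices are uniform on $\{1,\ldots,N\}$, and all of these are independent. A random permutation of the arguments of $\theta$ does not affect the law of $H_N$, so we assume that the law of $\theta$ is invariant under such permutations. We call $\theta$ \emph{sign-symmetric} if the random function $\theta(-\sigma_1,\sigma_2,\ldots,\sigma_K)$ has the same law as $\theta$.

\medskip\noindent
\textbf{Example 1.} ($K$-spin model) The clause $\beta g\sigma_1\cdots\sigma_K$ is sign-symmetric for every $K$ if $g$ is a symmetric integrable random variable.

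\medskip\noindent
\textbf{Example 2.} (Constraints with random literals) Let $\chi:\{-1,+1\}^K\to\{0,1\}$ be arbitrary and let $J_1,\ldots,J_K$ be independent fair signs. The clause $\beta\chi(J_1\sigma_1,\ldots,J_K\sigma_K)$, with its arguments put in random order, is sign-symmetric. This includes $K$-sat, $K$-xorsat and $1$-in-$K$ sat.

\medskip\noindent
\textbf{Cascades.} A \emph{cascade} consists of times $0=\zeta_0<\zeta_1<\cdots<\zeta_r=1$ and random elements $\omega_0,\ldots,\omega_r$ of standard Borel spaces, with any joint law. We say that $\omega_j$ is revealed at time $\zeta_j$, and we let $\FF_t=\sigma(\omega_j:\zeta_j\leq t)$. Times at which nothing is revealed may be added freely. Independent cascades can therefore be combined into one, their product.

Call a random variable $U$ on a cascade \emph{admissible} if $|U|$ is bounded by an integrable $\FF_0$-measurable variable. Define $\Lambda_1(U)=U$ and, going backwards,
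\begin{equation}\label{rec}
\Lambda_t(U)=\frac1{\zeta_j}\log\e\bigl[\exp\zeta_j\Lambda_{\zeta_j}(U)\,\big|\,\FF_t\bigr]
\quad\text{for }\zeta_{j-1}\leq t<\zeta_j.
\end{equation}
Let $\Lambda(U)=\e\Lambda_0(U)$. The \emph{tilt} by $U$ is the cascade in which, for each $j\geq1$, the conditional law of $\omega_j$ given the past is multiplied by the density
\begin{equation}\label{tilt}
\exp\zeta_j\bigl(\Lambda_{\zeta_j}(U)-\Lambda_{\zeta_{j-1}}(U)\bigr).
\end{equation}
The law of $\omega_0$ is unchanged. A superscript $U$ will refer to the tilted cascade.

\medskip\noindent
\textbf{Trees.} A \emph{tree} with $n$ leaves is a symmetric matrix $T=(t_{\ell\ell'})_{\ell,\ell'\leq n}$ with entries in $[0,1]$ such that $t_{\ell\ell}=1$ and $t_{\ell\ell''}\geq\min(t_{\ell\ell'},t_{\ell'\ell''})$. We picture it as $n$ vertical copies of $[0,1]$, with copies $\ell$ and $\ell'$ glued along $[0,t_{\ell\ell'}]$. For a point $v$ of the tree, $t_v$ is its height and $k_v$ is the number of branches going up from it. Tips have $k_v=0$ and branch points have $k_v\geq2$. We let $t_T$ be the smallest entry of $T$, and $T|_C$ the tree spanned by a set $C$ of leaves.

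When the tips are distinct, the \emph{shape} of $T$ is the leaf-labelled combinatorial tree obtained by forgetting the heights. On each shape, $dT$ denotes Lebesgue measure for the heights of the branch points. Let
\[
\m_n(dT)=\frac{1}{(n-1)!}\prod_{v:\,k_v\geq2}(k_v-2)!\,t_v^{k_v-2}\,dT,
\qquad \m=\sum_{n\geq1}2^{-n}\m_n .
\]
The probability measures $\m_n$ are exchangeable and consistent in $n$. They describe the genealogy of $n$ samples from a continuous Ruelle probability cascade \cite{BS}.

Given a cascade and a tree, draw $\omega_j$ at every point of height $\zeta_j$ from its conditional law given the variables below that point, independently at different points. This produces $n$ copies of the cascade, and we write $\e_T$ for their expectation. If $X$ is a variable on the cascade, $X^\ell$ is its value on copy $\ell$ and $\Law_T(X)$ is the law of $(X^1,\ldots,X^n)$. For variables $X,X'$ with values in the same finite set, possibly on different cascades, put
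\[
d(X,X')=\int\bigl\|\Law_T(X)-\Law_T(X')\bigr\|_{\mathrm{TV}}\,\m(dT).
\]

\medskip\noindent
\textbf{The order parameter.} A \emph{finite-RSB order parameter} $\pi$ is a cascade together with a variable $s\in\{-1,+1\}$. We write
\[
\pi_T=\Law_T(s),\qquad q_\pi(T)=\e_T\, s^1\cdots s^n .
\]
Let $\M$ be the set of these parameters, where two of them are identified if their distance is zero. Let $\Mb$ be the completion of $\M$. For $\pi\in\Mb$, both $\pi_T$ and $q_\pi(T)$ are defined for $\m$-almost all $T$. For the tree with two leaves that separate at height $t$ we write $q_\pi(t)$. On $\M$ this equals $\e(\e[s|\FF_t])^2$, so it always has a nondecreasing right-continuous version, which we use.

\medskip\noindent
\textbf{The M\'ezard-Parisi functional and the cavity equation.} For $\pi_1,\ldots,\pi_K\in\M$ with spins $s_1,\ldots,s_K$ on independent cascades, and with $\theta$ revealed at time $0$, let
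\[
\Phi(\pi_1,\ldots,\pi_K)=\Lambda\bigl(\theta(s_1,\ldots,s_K)\bigr),\qquad \Phi(\pi)=\Phi(\pi,\ldots,\pi).
\]
Next, take independent copies $s_{j,k}$ of $\pi\in\M$ and an independent fair sign $\eps$ revealed at time $1$. Consider
\begin{equation}\label{A}
A(\eps)=\sum_{k\leq\Poi(\lambda K)}\theta_k(s_{1,k},\ldots,s_{K-1,k},\eps),
\end{equation}
where the clauses and their number are revealed at time $0$. The M\'ezard-Parisi functional is
\[
\PP(\pi)=\log2+\Lambda\bigl(A(\eps)\bigr)-\lambda(K-1)\Phi(\pi).
\]
By property (R1) in Section \ref{SecCas}, this is the functional of \cite{rRSB} with $h=\e[s|\FF_{\zeta_{r-1}}]$, where $h$ may also depend on a root variable attached to the site. Let $\TT\pi\in\M$ be the spin $\eps$ on the cascade tilted by $A(\eps)$.

We show in Section \ref{SecCas} that $\Mb$ is compact and that $\Phi$, $\PP$ and $\TT$ extend continuously to $\Mb$. The \emph{cavity equation} is
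\begin{equation}\label{fix}
\TT\pi=\pi,\qquad \pi\in\Mb .
\end{equation}

\medskip\noindent
\textbf{Structure of asymptotic Gibbs measures.} In Section \ref{SecFac} we construct, for each $L\geq2$, a random function $H^{\rm pert}_{N,L}$ on $\{-1,+1\}^N$, independent of $H_N$, such that
\[
\e\|H^{\rm pert}_{N,L}\|_\infty\leq c_L .
\]
The constant $c_L\geq1$ depends only on $L$. We consider sequences of pairs $(N,L)$ with
\begin{equation}\label{NL}
L\to\infty,\qquad c_L/N\to0,
\end{equation}
so the perturbation changes the free energy by a vanishing amount. Let $(\sigma^\ell)_{\ell\geq1}$ be independent samples from the Gibbs measure proportional to $\exp(H_N+H^{\rm pert}_{N,L})$. As in \cite{Pspins,rRSB}, an asymptotic Gibbs measure is described by a limit in distribution $(s_i^\ell)_{i,\ell\geq1}$ of the arrays $(\sigma_i^\ell)$.

\begin{theorem}\label{ThStr}
Let $\theta$ be any clause, and let $(s_i^\ell)$ be a limit along a sequence satisfying (\ref{NL}). Then there is a probability measure $\Xi$ on the set of solutions of (\ref{fix}) such that, for all $k,n\geq1$,
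\begin{equation}\label{rep}
\Law\bigl((s_i^\ell)_{i\leq k,\,\ell\leq n}\bigr)=\iint\pi_T^{\otimes k}\,\m_n(dT)\,\Xi(d\pi).
\end{equation}
\end{theorem}

Thus, given $\pi$ and the genealogy $T$ of the replicas, the sites are independent and identically distributed. The random choice of $\pi$ plays the role of the variable $\omega_*$ in \cite[Theorem 2]{rRSB}. By the law of large numbers, the multi-overlap of the $n$ replicas equals $q_\pi(T)$ and their overlaps equal $q_\pi(t_{\ell\ell'})$.

In \cite{rRSB} the tree is read off from the overlaps, at the price of a modification of the model. The same can be done here. Call $\theta$ \emph{generic} if $K\geq3$ and the support of its law contains a neighbourhood of the zero function. To make any model generic, add an unused argument if $K=2$, and then add $\Poi(\eta N)$ clauses whose $2^K$ values are independent standard Gaussians. This changes $F_N$ by $O(\eta)$. The idea of using clauses with full support is from \cite{P26}.

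\begin{theorem}\label{ThRep}
If $\theta$ is generic and $\pi$ solves (\ref{fix}) then, outside an $\m$-null set, $q_\pi(T)$ depends on $T$ only through the array $(q_\pi(t_{\ell\ell'}))_{\ell\neq\ell'}$. In particular, given $\pi$ in (\ref{rep}), the multi-overlaps are determined by the overlaps.
\end{theorem}

This is an exact form of the reproducibility hypothesis. It is closely related to the approximate form proved in \cite{P26} along finer and finer partitions of the range of the overlap. Note that \cite{rRSB,P26} treat all measures that satisfy the Ghirlanda-Guerra identities and the cavity equations for spin distributions, while Theorem \ref{ThStr} concerns the limits produced by our perturbation.

\medskip\noindent
\textbf{The free energy.} Define
\[
\DD(\pi)=\Phi(\TT\pi)-K\Phi(\pi,\ldots,\pi,\TT\pi)+(K-1)\Phi(\pi).
\]
This vanishes on solutions of (\ref{fix}). We can now state our main result.

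\begin{theorem}\label{ThFE}
For every $K\geq2$, every $\lambda>0$ and every sign-symmetric clause, the free energy converges and
\begin{equation}\label{FE}
\lim_{N\to\infty}F_N=\min\bigl\{\PP(\pi):\pi\in\Mb,\ \TT\pi=\pi\bigr\}
=\inf_{\pi\in\M}\bigl(\PP(\pi)+\lambda\DD(\pi)\bigr).
\end{equation}
\end{theorem}

The last expression involves only finite-RSB parameters and has no constraint. The theorem also determines the ground state energy. If $F_N(\beta)$ is the free energy for the clause $\beta\theta$, then $\beta^{-1}F_N(\beta)$ is within $\beta^{-1}\log2$ of $N^{-1}\e\max_\sigma H_N(\sigma)$. Hence the latter converges, with limit $\lim_{\beta\to\infty}\beta^{-1}\lim_N F_N(\beta)$. In Example 2, this gives the limit of the optimal number of satisfied constraints per variable for every $\chi$.

When $\DD\leq0$, which is the kind of inequality used in the Franz-Leone interpolation, (\ref{FE}) reduces to the usual formula $\lim F_N=\inf_\M\PP$. In general the usual formula fails.

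\medskip\noindent
\textbf{Example 3.} Let $K=2$ and $\theta=\log16\cdot\I(\sigma_1=J_1,\sigma_2=J_2)$, and let $\lambda\to0$. On average, $O(\lambda^2N+1)$ clauses repeat a site or share a site with another clause. Deleting them shows that $\lim F_N=\log2+\lambda\log(19/4)+O(\lambda^2)$. Now let $\pi$ be a fair sign revealed at time $0$. Then $\Lambda(A(\eps))=\lambda\log(17/2)+O(\lambda^2)$ and $\Phi(\pi)=\log2$, so $\PP(\pi)=\log2+\lambda\log(17/4)+O(\lambda^2)$. Therefore $\inf_\M\PP<\lim F_N$ for small $\lambda$.

\medskip
We do not know whether the constraint in (\ref{FE}) can be dropped in the particular case of the $K$-spin model with odd $K$. Our proof also does not allow a deterministic external field.

\section{General idea of the proof}

Section \ref{SecCas} collects the rules for computing with cascades. In Section \ref{SecFac} we show that, after a perturbation whose size does not depend on $N$, the spins of any system at a few random sites behave like independent copies of one random order parameter. In Section \ref{SecCav} we add two spins to the system and find that this parameter solves (\ref{fix}). Adding one spin then gives a solution with $\PP(\pi)\leq\liminf F_N$. Theorem \ref{ThRep} is proved in Section \ref{SecRep} and is not used elsewhere.

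The upper bound goes through a Legendre transform $\Ent(\pi)$ of the free energy of a single spin in a Poisson sum of hierarchical external fields. In Section \ref{SecConc} we show that this one-spin free energy is concave in the Poisson intensities, by splitting the sum into two independent halves. This allows us to compute $\Ent(\TT\pi)$. In Section \ref{SecUp} we prove that
\[
\limsup_{N\to\infty}F_N\leq\Ent(\pi)+\lambda\Phi(\pi).
\]
For this we let the system choose how many external fields of each type to add, charging for each field the gain in free energy that it would produce on $\pi$. After this choice, one more field cannot gain much more than its price. A clause acts on each of its arguments as an external field, so one more clause cannot gain much more than $\Phi(\pi)$. This takes the place of the sign of the Franz-Leone remainder.

\section{Key properties of cascades}\label{SecCas}

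The following rules are checked by backward induction in (\ref{rec}). The map $\Lambda_t$ is monotone and commutes with the addition of $\FF_t$-measurable variables. Tilting by $U$ and then by $V$ is the same as tilting by $U+V$, and
\begin{equation}\label{chain}
\Lambda_t(U+V)=\Lambda_t(U)+\Lambda^U_t(V),\qquad
\frac{d}{du}\Lambda_t(uV)=\e^{uV}[V|\FF_t].
\end{equation}
If $U$ and $V$ are defined on independent cascades then $\Lambda_t(U+V)=\Lambda_t(U)+\Lambda_t(V)$, and the tilt by $U+V$ is the product of the two tilts. In these statements $U$ need not be admissible, provided that (\ref{rec}) gives finite values. Summation by parts shows that the product of the densities (\ref{tilt}) is $\exp(U-\int_0^1\Lambda_t(U)dt)$. In particular, it is at least $\exp(-2\|U\|_\infty)$.

We use two standard facts about Ruelle probability cascades. Let $(v_\alpha)_{\alpha\in\mathbb{N}^{r-1}}$ be the cascade weights with parameters $\zeta_1,\ldots,\zeta_{r-1}$. Independently of the weights, generate $\omega_0,\ldots,\omega_{r-1}$ from their conditional laws along the infinite tree with leaves $\mathbb{N}^{r-1}$. Let $\la\,\cdot\,\ra$ denote the average over $\alpha$ with weights $v_\alpha$ and over $\omega_r$ with its conditional law given the path to $\alpha$. For admissible $U$:
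\begin{enumerate}
\item[(R1)] $\Lambda_0(U)=\e[\log\la e^U\ra\,|\,\omega_0]$.
\item[(R2)] If $n$ copies of $(\omega_0,\ldots,\omega_r)$ are sampled independently from $\la\,\cdot\;e^U\ra/\la e^U\ra$, then a bounded function $g$ of them has expectation $\int\e^U_Tg\;\m_n(dT)$.
\end{enumerate}
The first is \cite[Theorem 2.9]{book}. The second is the invariance property \cite[Theorem 4.4]{book}, also stated in \cite[Section 4]{rRSB}, combined with the description of the genealogy in \cite{BS}. Both are applied given $\omega_0$. If $|z|$ is bounded by an $\FF_0$-measurable variable smaller than $1$, then (R1), together with (R2) for $U=0$, gives
\begin{equation}\label{log}
\Lambda_0\bigl(\log(1+z)\bigr)=\sum_{n\geq1}\frac{(-1)^{n+1}}{n}\int\e_T[z^1\cdots z^n|\FF_0]\,\m_n(dT).
\end{equation}

Derivatives of tree expectations are expressed through the signed measure
\[
\kappa_T=-(\text{length measure})+\sum_v(1-k_v)\,t_v\,\delta_v
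\]
on the points of $T$, where the sum runs over tips and branch points. This is a continuous form of the extension rule in \cite{OAI}. Let $T+x$ be the tree with one more leaf, which separates from $T$ at the point $x$. If $x$ is a tip, the new leaf duplicates an old one. Attaching $m$ leaves in turn, each according to the measure $\kappa$ of the current tree, defines a signed kernel $\kappa^m(T,dT')$. Let $|\kappa|^m$ be the kernel obtained in the same way from $|\kappa|$.

\begin{lemma}\label{LemK}
Let $T$ have $n$ leaves.
\begin{enumerate}
\item[(i)] The set of points above $x$, including $x$, has $\kappa_T$-mass $t_x$. So does each branch going up from $x$, with $x$ excluded.
\item[(ii)] For a nonempty set $C$ of leaves of $T$, deleting the other leaves of $T$ maps $\kappa^m(T,\cdot)$ to $\kappa^m(T|_C,\cdot)$.
\item[(iii)] The mass of $|\kappa|^m(T,\cdot)$ is at most $2^mn(n+1)\cdots(n+m-1)$. If the edge or vertex used in each step is specified, this measure is at most $C(n,m)$ times Lebesgue measure for the heights of the newly created branch points.
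\item[(iv)] For bounded $V$ and a bounded function $g$ of the $n$ copies,
\[
\frac{d}{du}\e_T^{uV}g=\int\e^{uV}_{T+x}\bigl[g\,V^{n+1}\bigr]\,\kappa_T(dx),
\]
where $V^{n+1}$ is the value of $V$ on the new copy.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) We argue downwards from the tips, which have mass $1$. A branch from $x$ whose first vertex is $v$ has mass $-(t_v-t_x)+t_v=t_x$. The set above $x$ then has mass $(1-k_x)t_x+k_xt_x=t_x$.

(ii) When a branch going up from $x$ is deleted, its mass $t_x$ moves to $x$. This agrees with the decrease of $k_x$ by one. Apply this in each of the $m$ steps.

(iii) By (i) the total mass of $\kappa_T$ is zero, and its positive part has mass at most $n$. This gives the first claim. A step either uses an atom of bounded weight and creates no branch point, or uses the length measure on an edge and creates one.

(iv) The density of $\e_T^{uV}$ with respect to $\e_T$ is the product of the factors (\ref{tilt}) over all $j\geq1$ and all points of height $\zeta_j$. By (i), it equals $\exp\int\Lambda_{t_x}(uV)\,\kappa_T(dx)$, where $\Lambda_{t_x}$ is evaluated on the path to $x$. Differentiate using (\ref{chain}).
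\end{proof}

\begin{lemma}\label{LemC}
Let $X,X'$ take values in a finite set, and let $U$ be a real function on this set. Let $\tilde X,\tilde X'$ be the same variables on the cascades tilted by $U(X)$ and $U(X')$. As $d(X,X')\to0$, both $d(\tilde X,\tilde X')$ and $|\Lambda(U(X))-\Lambda(U(X'))|$ tend to zero, at a rate that depends only on a bound for $\|U\|_\infty$.
\end{lemma}

\begin{proof}
Suppose first that $\|U\|_\infty\leq1/4$. By Lemma \ref{LemK}(iii) and (iv), the function $u\mapsto\e_T^{uU(X)}g$ equals its Taylor series on $[0,1]$. Therefore
\[
\|\Law_T(\tilde X)-\Law_T(\tilde X')\|_{\rm TV}\leq
\sum_{m\geq0}\frac{4^{-m}}{m!}\int\|\Law_{T'}(X)-\Law_{T'}(X')\|_{\rm TV}\,|\kappa|^m(T,dT').
\]
Integrate over $\m_n(dT)$ and remove duplicate leaves from $T'$. The right side becomes an integral against a fixed finite measure, which is absolutely continuous with respect to $\m$ by Lemma \ref{LemK}(iii). It thus tends to zero with $d(X,X')$. This holds for each $n$, which proves the first claim. For general $U$, tilt $k$ times by $U/k$. The second claim follows from the first, since $\Lambda(U(X))=\int_0^1\e^{uU(X)}U(X)\,du$.
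\end{proof}

By dominated convergence, the lemma extends to an independent random function $U$ revealed at time $0$ with $\e\|U\|_\infty<\infty$. The number of its arguments may also be random. Since $d$ is subadditive over products, $\Phi$, $\PP$ and $\TT$ are uniformly continuous on $\M$, and they extend to $\Mb$.

For a spin $s$ on a cascade and $t\leq t_T$, all copies share $\FF_t$, and we define
\[
P^T_t=\e_T[s^1\cdots s^n|\FF_t],\qquad P^T=P^T_{t_T}.
\]
If $T$ splits at its lowest branch point into $T_1,\ldots,T_k$ then
\begin{equation}\label{prod}
P^T=\prod_{i\leq k}\e[P^{T_i}|\FF_{t_T}].
\end{equation}

\begin{lemma}\label{LemR}
For each shape there is a constant $C$ such that, for all spins and all $w>0$,
\[
\int\sup_{T'}\|P^T-P^{T'}\|_2\,dT\leq C\sqrt w .
\]
The supremum is over trees of the same shape whose heights are within $w$ of those of $T$. Consequently, $\Mb$ is compact.
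\end{lemma}

\begin{proof}
There is nothing to prove for one leaf. Otherwise let $a_i(t)=\|\e[P^{T_i}|\FF_t]\|_2^2$, extended by constants outside $[0,1]$. By (\ref{prod}) and the orthogonality of martingale increments,
\[
\|P^T-P^{T'}\|_2\leq\sum_{i}\|P^{T_i}-P^{T_i'}\|_2+\sum_i\bigl(a_i(t_T+w)-a_i(t_T-w)\bigr)^{1/2}.
\]
The function $a_i$ is nondecreasing with values in $[0,1]$, so $\int(a_i(t+w)-a_i(t-w))dt\leq2w$. The estimate follows by the Cauchy-Schwarz inequality and induction.

Now divide the set of heights into cubes of side $w$ and select one tree in each. Since $q_\pi(T)=\e P^T$, the function $q_\pi$ is within $C\sqrt w$ in $L^1(dT)$ of a function that is bounded by $1$ and constant on these cubes. So the functions $q_\pi$ form a totally bounded set on each shape. The Fourier coefficients of $\pi_T$ are the values of $q_\pi$ on subtrees of $T$, and hence $\M$ is totally bounded.
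\end{proof}

\section{A perturbation that makes the sites independent}\label{SecFac}

A \emph{system of depth $L$} is a cascade with times $0,1/L,\ldots,1$ together with a variable $\sigma\in\{-1,+1\}^N$. Below, $I,I_1,I_2,\ldots$ are independent uniform sites revealed at time $0$.

Let $2\leq m\leq L$, and let $j=(j_{ac})_{1\leq a<c\leq m}$ be an array with entries in $\{0,\ldots,L-1\}$. For $a<c$, take independent fair signs $\eta_{ac}$ and $\eta'_{ac}$, revealed at times $j_{ac}/L$ and $(j_{ac}+1)/L$. Define
\[
V_a(\sigma)=\sigma_I\prod_{c>a}(\eta_{ac}+\eta'_{ac})\prod_{c<a}(\eta_{ca}-\eta'_{ca}),\qquad a\leq m .
\]
Suppose that $V_a$ is evaluated on leaf $a$ of a tree. Then the average of the product of $V_1,\ldots,V_m$ over the signs and $I$ equals
\begin{equation}\label{marks}
\frac1N\sum_{i\leq N}\sigma_i^1\cdots\sigma_i^m\ \prod_{a<c}\I\bigl(\lfloor Lt_{ac}\rfloor=j_{ac}\bigr),
\end{equation}
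because the pair $a<c$ contributes $\I(Lt_{ac}\geq j_{ac})-\I(Lt_{ac}\geq j_{ac}+1)$.

For each $m$, each $j$ and each nonempty $C\subseteq\{1,\ldots,m\}$, take $\Poi(\tau)$ independent copies of $u\sum_{a\in C}V_a(\sigma)$, each with its own site and signs. The Poisson numbers are independent and are revealed at time $0$. Let $W_L(\sigma)$ be the sum of all these terms. The parameters $u>0$ and $\tau\geq1$ depend only on $L$ and are chosen in the next lemma, with $u$ small enough that each term is bounded by $1$. Let $c_L$ be the expected number of terms, and set
\[
H^{\rm pert}_{N,L}(\sigma)=\log\la\exp W_L(\sigma)\ra ,
\]
where $\la\,\cdot\,\ra$ is the average in (R1) for the cascade of $W_L$.

Given a system of depth $L$, its \emph{perturbed version} is its product with the cascade of $W_L$, tilted by $W_L(\sigma)$. In the rest of this section, expectations refer to a perturbed system. The notation $o(1)$ means convergence to zero as $L\to\infty$, \emph{uniformly over $N$ and over the original system}.

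\begin{lemma}\label{LemS}
One can choose $u$ and $\tau$ so that the following holds for every perturbed system, every $m$ and $j$ as above and every tree $\mathsf A$ with at most $L$ leaves. Let $\nu$ be the restriction of $\kappa^m(\mathsf A,\cdot)$ to the trees whose new leaves satisfy $\lfloor Lt_{ac}\rfloor=j_{ac}$ for all $a<c$. Then
\[
\Bigl|\int\e_T[R_{\rm old}R_{\rm new}]\,\nu(dT)\Bigr|\leq L^{-L}.
\]
Here $R_{\rm old}$ and $R_{\rm new}$ are the multi-overlaps $N^{-1}\sum_i\prod_\ell\sigma_i^\ell$ of the old and of the new leaves.
\end{lemma}

\begin{proof}
Take a fresh copy of $V_1,\ldots,V_m$, and let $\phi(u_1,\ldots,u_m)$ be the value of $\e_{\mathsf A}R_{\rm old}$ after a further tilt by $\sum_au_aV_a$. By Lemma \ref{LemK}(iv) and (\ref{marks}), the integral in question is $\partial_1\cdots\partial_m\phi(0)$.

At a nonzero vertex of $\{0,u\}^m$, the further tilt amounts to increasing one of the Poisson numbers by $1$. Tilting does not affect the law of these numbers, and the total variation distance between $\Poi(\tau)$ and $\Poi(\tau)+1$ is $\frac12\e|\Poi(\tau)/\tau-1|\leq\frac12\tau^{-1/2}$. Therefore $\phi$ is within $\tau^{-1/2}$ of $\phi(0)$ at all vertices. By Lemma \ref{LemK}, the derivatives of $\phi$ of order $m+1$ are bounded in terms of $L$. Comparing the mixed derivative with the mixed difference, we get
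\[
|\partial_1\cdots\partial_m\phi(0)|\leq C(L)\,u+2^mu^{-m}\tau^{-1/2}.
\]
It remains to choose $u$ small and then $\tau$ large.
\end{proof}

These are identities of the stochastic stability type \cite{AC}. In contrast with those of \cite{OAI}, they require no concentration estimate and no choice of parameters depending on the system.

For $x,y\in\mathbb{R}^N$ write $x\cdot y=N^{-1}\sum_ix_iy_i$, and for a random vector let $\|X\|_2^2=\e\,X\cdot X$. For a tree $S$, let $\sigma^S$ be the vector with coordinates $\prod_\ell\sigma_i^\ell$, and let $P^S=\e_S[\sigma^S|\FF_{t_S}]$. Lemma \ref{LemR} holds for these vectors, as one sees by applying it to the spin $\sigma_I$. Define
\[
\Delta(X,t)=\Bigl(\e\max_{v\in[-1,1]^N}\Var(v\cdot X\,|\,\FF_t)\Bigr)^{1/2}.
\]
If a random $v\in[-1,1]^N$ is conditionally independent of $X$ given $\FF_t$ then
\begin{equation}\label{replace}
\bigl\|v\cdot(X-\e[X|\FF_t])\bigr\|_2\leq\Delta(X,t).
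\end{equation}
If $S$ splits at its lowest branch point into $S_1,\ldots,S_k$, we can replace the factors $\sigma^{S_i}$ by their conditional means one at a time. Doing this conditionally on $\FF_{t_S}$ gives
\begin{equation}\label{join}
\Delta(\sigma^S,t_S)\leq\sum_{i\leq k}\Delta(\sigma^{S_i},t_S).
\end{equation}

\begin{lemma}\label{LemD}
For every shape and every $\gamma\in(0,1)$,
\[
\int\sup_{\gamma\leq t\leq t_S}\Delta(\sigma^S,t)\,dS=o(1),
\]
where an empty supremum is zero.
\end{lemma}

\begin{proof}
We use induction on the number $n$ of leaves. Let $b$ be the number of branch points. Constants $C$ depend only on $n$ and $\gamma$.

\emph{Step 1: reduction.} We have $\int\Delta(\sigma^S,t_S)dS=o(1)$. For $n=1$ this holds because $t_S=1$. For $n\geq2$ it follows from (\ref{join}) and the induction hypothesis, used with arbitrarily small $\gamma$. By the law of total variance,
\[
\Delta(\sigma^S,t)^2\leq\Delta(\sigma^S,t_S)^2+\Delta(P^S,t)^2,
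\]
so it remains to bound $\Delta(P^S,t)$.

Discarding a set of measure $O(1/L)$, we assume that the heights of the branch points are at distance at least $3/L$ from one another and from $0$ and $1$. Let $S'$ be obtained by raising all these heights by $1/L$, and put
\[
e(S)=\Delta(\sigma^S,t_S)+\Delta(\sigma^{S'},t_{S'})+\|P^S-P^{S'}\|_2 .
\]
Then $\int e(S)dS=o(1)$, by the above and Lemma \ref{LemR}. None of these quantities changes when heights are rounded down to multiples of $1/L$. So we assume that the heights of $S$ and the time $t\in[\gamma/2,t_S)$ are such multiples. It suffices to prove that, for large $L$,
\begin{equation}\label{goal}
\Delta(P^S,t)^4\leq C\bigl(e(S)+1/L\bigr).
\end{equation}

\emph{Step 2: the weights.} Let $\mathsf A$ consist of two copies of $S$ that separate at height $t$, and let $\mathsf B$ consist of two copies of $S'$ that separate at height $t$. We apply Lemma \ref{LemS} with $m=2n$, requiring that the tree of the new leaves round down to $\mathsf B$. We order the new leaves so that the first two, $x$ and $y$, belong to different copies of $S'$.

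In every tree allowed by $\nu$, the $2b$ upper branch points $v$ of $\mathsf B$ correspond to $2b$ distinct branch points, with heights in the intervals $[t_v,t_v+1/L)$. These intervals contain no branching height of $\mathsf A$, so the $2b$ points are newly created. Lemma \ref{LemK}(iii) then bounds the total variation of $\nu$:
\begin{equation}\label{absmass}
\|\nu\|\leq CL^{-2b}.
\end{equation}

Next we compute the signed mass of each step after the first two. Suppose that, in $\mathsf B$, the next leaf separates from the earlier new leaves at $v$, and that these earlier leaves occupy $k\geq1$ branches at $v$. The allowed attachment points are those above a certain point of height $t_v$ and not above any of $k$ descendants of this point of height $t_v+1/L$. By Lemma \ref{LemK}(i) their mass is $t_v-k(t_v+1/L)$, wherever the earlier leaves were attached. So, for any allowed positions of $x$ and $y$, the remaining steps have total mass
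\begin{equation}\label{signedmass}
c=\prod_v\prod_{k=1}^{k_v-1}\bigl(t_v-k(t_v+1/L)\bigr),\qquad |c|\geq L^{-2b}\,t^{2n},
\end{equation}
where $v$ runs over the upper branch points of $\mathsf B$.

\emph{Step 3: reduction to four leaves.} Write $P=P^S$, and let $1$ and $2$ be old leaves in different copies of $S$. Under each tree allowed by $\nu$, the old copies are distributed as under $\e_{\mathsf A}$ and the new copies as under $\e_{\mathsf B}$. Applying (\ref{replace}) to each copy of $S$ and of $S'$ in turn, we get
\[
\|R_{\rm old}-P^1\cdot P^2\|_2+\|R_{\rm new}-P^x\cdot P^y\|_2\leq2e(S).
\]
Let $t'=t+1/L$ and
\[
J=\int\I(t\leq t_{xy}<t')\;\e_T\bigl[(P^1\cdot P^2)(P^x\cdot P^y)\bigr]\,\kappa^2(\mathsf A|_{\{1,2\}},dT).
\]
Lemma \ref{LemS}, Lemma \ref{LemK}(ii) and (\ref{absmass}) give $|cJ|\leq L^{-L}+CL^{-2b}e(S)$. By (\ref{signedmass}),
\begin{equation}\label{Jbound}
|J|\leq C\bigl(e(S)+1/L\bigr).
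\end{equation}

\emph{Step 4: computation of $J$.} Let $P_h=\e[P|\FF_h]$ and $\xi_j=P_{j/L}-P_{(j-1)/L}$. Consider the positive semidefinite matrices
\[
D=\frac1NP_tP_t^{\top},\qquad
\Gamma=\frac1N\sum_{tL<j\leq L}\frac jL\,\e[\xi_j\xi_j^\top|\FF_t],\qquad
G=t'D+\Gamma ,
\]
whose traces are at most $1$. By an arm we mean one of the two parts of $\mathsf A|_{\{1,2\}}$ at heights at least $t'$. If $x$ is attached to the first arm at height $h$ then
\[
\e[P^1(P^x)^\top|\FF_t]=P_tP_t^\top+\sum_{tL<j\leq hL}\e[\xi_j\xi_j^\top|\FF_t].
\]
By Lemma \ref{LemK}(i), the integral of this over the arm is $NG$. Call a leaf fresh if it is attached at a height in $[t,t')$ above the branch point of $1$ and $2$. Given $\FF_t$, a fresh copy is independent of the others.

If $x$ is attached below height $t$, then $y$ must be attached to a segment of length $1/L$, and the contribution to $J$ is $O(1/L)$. If $x$ and $y$ are attached to different arms, the contribution is $2\e\tr G^2$. There are four ways to have one leaf on an arm and the other fresh, and each contributes $(t-2t')\e\tr GD$. Two fresh leaves contribute $(t-2t')(t-3t')\e\tr D^2$. These are all the cases, so
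\[
J=\e\tr\bigl(2G^2-4t'GD+2t'^2D^2\bigr)+O(1/L)=2\,\e\tr\Gamma^2+O(1/L).
\]
Finally, $\Gamma\geq tN^{-1}\Cov(P|\FF_t)$ as quadratic forms. Hence $\Var(v\cdot P|\FF_t)\leq t^{-1}(\tr\Gamma^2)^{1/2}$ for all $v\in[-1,1]^N$, and $\Delta(P,t)^4\leq t^{-2}\e\tr\Gamma^2$. Together with (\ref{Jbound}), this proves (\ref{goal}).
\end{proof}

The conditional law of a cascade given $\FF_\gamma$ is again a cascade, in which the variables revealed up to time $\gamma$ are constant. Condition a perturbed system in this way, and then adjoin fresh sites $I_1,I_2,\ldots$\,. Let $X_{k,\gamma}$ be the variable $(\sigma_{I_1},\ldots,\sigma_{I_k})$ on the resulting random cascade, and let $\pi_\gamma\in\M$ be the random order parameter $X_{1,\gamma}$. We write $\pi^{\otimes k}$ for the vector of spins on the product of $k$ copies of $\pi$.

\begin{theorem}\label{ThFac}
For every $k\geq1$ and $\gamma\in(0,1)$, we have $\e\,d(X_{k,\gamma},\pi_\gamma^{\otimes k})=o(1)$.
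\end{theorem}

\begin{proof}
Sampling the conditioned system along $T$ is the same as sampling along $T^\gamma=(\max(t_{\ell\ell'},\gamma))$ given $\FF_\gamma$. Let $R_C$ be the multi-overlap of a set $C$ of leaves, with $R_\emptyset=1$. The Fourier coefficients of $\Law_T(X_{k,\gamma})$ and $\Law_T(\pi_\gamma^{\otimes k})$ are
\[
\e_{T^\gamma}\Bigl[\prod_{p\leq k}R_{C_p}\Big|\FF_\gamma\Bigr]
\quad\text{and}\quad
\prod_{p\leq k}\e_{T^\gamma}[R_{C_p}|\FF_\gamma].
\]
Their distance in $L^1$ is at most $\sum_p\|R_{C_p}-\e_{T^\gamma}[R_{C_p}|\FF_\gamma]\|_2$. By (\ref{join}), the $p$th term is at most $\sum_S\Delta(\sigma^S,\gamma)$, where $S$ runs over the trees spanned by the classes of $C_p$ under the relation $t_{\ell\ell'}>\gamma$. By Lemma \ref{LemD}, the integral of this sum over $\m_n(dT)$ is $o(1)$ for each $n$.
\end{proof}

\section{The cavity equation and the lower bound}\label{SecCav}

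Consider the cascade in which $H_N$ is revealed at time $0$ and a uniform $\sigma\in\{-1,+1\}^N$ is revealed at time $1$. Take its product with the cascade of $W_L$, and put
\[
a_{N,L}=N\log2+\Lambda\bigl(H_N(\sigma)+W_L(\sigma)\bigr).
\]
Then $|a_{N,L}-NF_N|\leq c_L$. We call the tilt by $H_N(\sigma)+W_L(\sigma)$ the $N$-system. It is the perturbed version of the tilt by $H_N(\sigma)$, so Theorem \ref{ThFac} applies to it.

Fix a sequence satisfying (\ref{NL}). Choose $\gamma=\gamma_L\to0$ so slowly that the conclusion of Theorem \ref{ThFac} still holds for every $k$. Let $\Xi_N$ be the law of $\pi_\gamma$ for the $N$-system. Consider the \emph{mixture cascade} in which $\pi$ is drawn from $\Xi_N$ at time $0$ and, given $\pi$, the spins $s_1,s_2,\ldots$ are independent copies of $\pi$. If $t_T>\gamma$ then $\Law_T(\sigma_{I_1},\ldots,\sigma_{I_k})$ is the expectation of $\Law_T(X_{k,\gamma})$. Since $\m(t_T\leq\gamma)\to0$, we obtain
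\begin{equation}\label{mix}
d\bigl((\sigma_{I_1},\ldots,\sigma_{I_k}),(s_1,\ldots,s_k)\bigr)\to0\qquad\text{for every }k.
\end{equation}
On the mixture cascade, tilts and the functional $\Lambda$ are computed for each $\pi$ separately and then averaged over $\Xi_N$.

\begin{proof}[Proof of Theorem \ref{ThStr}]
By compactness, we may assume that $\Xi_N$ converges weakly to a measure $\Xi$ on $\Mb$. By (R2), $n$ replicas from the Gibbs measure of $H_N+H^{\rm pert}_{N,L}$ have the averaged law $\int\Law_T(\sigma)\m_n(dT)$, computed in the $N$-system. The sites are exchangeable, so (\ref{mix}) implies (\ref{rep}). It remains to show that $\Xi$ is carried by the solutions of (\ref{fix}).

Consider the $(N+2)$-system with the same $L$, and call its last two spins $\eps_1,\eps_2$. The number of clauses that involve only the first $N$ sites is Poisson with mean $\lambda N+O(1)$, and its total variation distance from $\Poi(\lambda N)$ tends to zero. For $p=1,2$, the number of clauses that involve $\eps_p$ once and otherwise only the first $N$ sites is Poisson with mean tending to $\lambda K$. With probability tending to one there are no other clauses and, since $c_L/N\to0$, no term of $W_L$ involves $\eps_1$ or $\eps_2$.

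All of this concerns variables revealed at time $0$, whose law is not affected by tilting. Up to a vanishing error in $d$, the $(N+2)$-system is therefore obtained from the $N$-system by adjoining two fair signs and tilting by $A_1(\eps_1)+A_2(\eps_2)$. Here $A_1,A_2$ are independent versions of (\ref{A}), evaluated on the spins of the $N$-system at fresh uniform sites. By (\ref{mix}) and Lemma \ref{LemC}, we may replace these spins by those of the mixture cascade. There, given $\pi$, the two tilts act on independent cascades. Hence, in the $(N+2)$-system and with $I_1,I_2$ uniform on $\{1,\ldots,N\}$, the three functions
\[
\e_T\prod_\ell\eps_1^\ell\eps_2^\ell,\qquad
\e_T\prod_\ell\eps_1^\ell\sigma_{I_1}^\ell,\qquad
\e_T\prod_\ell\sigma_{I_1}^\ell\sigma_{I_2}^\ell
\]
converge in $L^1(\m)$ to
\[
\int q_{\TT\pi}(T)^2\,\Xi(d\pi),\qquad
\int q_{\TT\pi}(T)q_\pi(T)\,\Xi(d\pi),\qquad
\int q_\pi(T)^2\,\Xi(d\pi).
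\]
By the exchangeability of the $N+2$ sites, the three functions differ by at most $2/N$. So the limits coincide and $\iint(q_{\TT\pi}-q_\pi)^2d\m\,d\Xi=0$. This means that $\TT\pi=\pi$ for $\Xi$-almost all $\pi$.
\end{proof}

The Aizenman-Sims-Starr scheme \cite{ASS}, in the form used for diluted models in \cite{Pspins}, now gives the lower bound.

\begin{lemma}\label{LemLow}
For any clause, there is a solution $\pi$ of (\ref{fix}) with $\PP(\pi)\leq\liminf_{N\to\infty} F_N$.
\end{lemma}

\begin{proof}
For fixed $L$, we have $\liminf_N(a_{N+1,L}-a_{N,L})\leq\liminf_Na_{N,L}/N=\liminf_NF_N$. So there is a sequence satisfying (\ref{NL}) along which the upper limit of $a_{N+1,L}-a_{N,L}$ is at most $\liminf_N F_N$. We may assume that $\Xi_N\to\Xi$. By the proof above, $\Xi$ is carried by the solutions of (\ref{fix}).

Let $H'$ be the sum of the clauses of $H_{N+1}$ that avoid the last site. Their number is Poisson with mean $\lambda N(N/(N+1))^{K-1}$. In law, $H_N$ is $H'$ plus a sum $B$ of further independent clauses, whose mean number tends to $\lambda(K-1)$. Also, $H_{N+1}$ is $H'$ plus a cavity field $A(\eps)$, up to terms whose expected supremum norm tends to zero. Moving the terms of $W_L$ from the site $N+1$ to uniform sites in $\{1,\ldots,N\}$ changes $a_{N+1,L}$ by at most $2c_L/N$. By (\ref{chain}),
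\[
a_{N+1,L}-a_{N,L}-\bigl(\log2+\Lambda'(A(\eps))-\Lambda'(B)\bigr)\to0,
\]
where $\Lambda'$ refers to the tilt by $H'+W_L$. The total variation distance between the laws of $H'$ and $H_N$ tends to zero, so (\ref{mix}) holds for this tilt as well. On the mixture cascade, given $\pi$, each clause of $B$ contributes $\Phi(\pi)$. Lemma \ref{LemC} therefore shows that $a_{N+1,L}-a_{N,L}\to\int\PP\,d\Xi$, and the claim follows.
\end{proof}

\section{Reproducibility as a consequence of the cavity equation}\label{SecRep}

Let $\theta$ be generic, let $\pi$ solve (\ref{fix}), and choose $\pi_j\in\M$ converging to $\pi$. In this section $P_t^T$ refers to $\pi_j$, and limits are taken as $j\to\infty$.

\begin{lemma}\label{LemFlat}
If $a<b$ belong to an open subinterval of $(0,1)$ on which $q_\pi$ is constant, then $\|P_b^T-P_a^T\|_2\to0$ in $\m$-measure on $\{T:t_T>b\}$.
\end{lemma}

\begin{proof}
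We have $\TT\pi_j\to\pi$ and the functions $q_{\TT\pi_j}(t)$ are monotone, so $q_{\TT\pi_j}(b)-q_{\TT\pi_j}(a)\to0$. Take $K-1$ independent copies of $\pi_j$ and a fair sign $\eps$ revealed at time $1$. For a function $U=U(s_1,\ldots,s_{K-1},\eps)$, let
\[
\delta_j(U)=\e^U\bigl(\e^U[\eps|\FF_b]-\e^U[\eps|\FF_a]\bigr)^2 .
\]
The event that (\ref{A}) has exactly one term shows that
\[
\lambda Ke^{-\lambda K}\,\e\delta_j(\theta)\leq q_{\TT\pi_j}(b)-q_{\TT\pi_j}(a)\to0 .
\]
The function $\delta_j$ is a difference of two tree expectations, so it is Lipschitz in $U$ uniformly in $j$, by Lemma \ref{LemK}. Hence $\delta_j(U)\to0$ for every $U$ in the support of the law of $\theta$.

Let $V=\log(1+ws_1s_2)$. For small $w>0$, the support contains $U=uV+\log(1+\eps V)$ for all $u\in[0,1]$. The tilt by this $U$ is the tilt by $uV$ followed by the change of density $1+\eps V$. Therefore
\[
\e^U[\eps|\FF_t]=\e^{uV}[V|\FF_t]=\frac{d}{du}\Lambda_t(uV)\qquad\text{for }t<1 .
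\]
The density of the tilt by $uV$ is bounded below uniformly in $j$. Integrating over $u$, we find that $\|\Lambda_b(V)-\Lambda_a(V)\|_2\to0$ under the original law. In particular, $\|\Lambda_b(V)-\e[\Lambda_b(V)|\FF_a]\|_2\to0$.

For $i=1,2$, let $Q_i$ be the random function $q$ of the spin $s_i$ conditioned on $\FF_b$. By (\ref{log}),
\[
\Lambda_b(V)=\sum_{n\geq1}\frac{(-1)^{n+1}w^n}{n}Z_n,\qquad Z_n=\int Q_1Q_2\,d\m_n .
\]
Since $|Z_n|\leq1$ and $w$ can be arbitrarily small, induction on $n$ gives $\|Z_n-\e[Z_n|\FF_a]\|_2\to0$ for every $n$.

Fix $n$, put $Y_i=Q_i-\e[Q_i|\FF_a]$, and let $\Sigma=\e\,Y_1\otimes Y_1$ be the covariance operator on $L^2(\m_n)$. The two copies are independent, so
\[
\|\Sigma\|_{\rm HS}^2=\e\Bigl(\int Y_1Y_2\,d\m_n\Bigr)^2\leq\|Z_n-\e[Z_n|\FF_a]\|_2^2\to0 .
\]
By Lemma \ref{LemR}, $Q_1$ takes values in a compact subset of $L^2(\m_n)$ that does not depend on $j$. Given $\eta>0$, this set lies within distance $\eta$ of a subspace of some finite dimension $p$. Thus $\tr\Sigma\leq\sqrt p\,\|\Sigma\|_{\rm HS}+\eta^2$, and we conclude that $\tr\Sigma=\int\e Y_1(T)^2\m_n(dT)\to0$. It remains to note that $Y_1(T)=P_b^T-P_a^T$ when $t_T>b$.
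\end{proof}

\begin{proof}[Proof of Theorem \ref{ThRep}]
Passing to a subsequence, we find a set of trees of full measure on which $q_{\pi_j}(T)\to q_\pi(T)$, and on which the convergence in Lemma \ref{LemFlat} holds for all rational $a<b<t_T$ as in that lemma. We may assume that this set is closed under $T\mapsto T|_C$. We may also assume that no branching height of its trees is an endpoint of a maximal interval of constancy of $q_\pi$.

Let $T,T'$ belong to this set and have the same array $(q_\pi(t_{\ell\ell'}))_{\ell\neq\ell'}$. We show by induction on the number of leaves that $\|P_t^T-P_t^{T'}\|_2\to0$ for all $t\leq\min(t_T,t_{T'})$. Taking expectations then gives $q_\pi(T)=q_\pi(T')$.

The claim is trivial for one leaf. Otherwise let $q_*$ be the smallest entry of the array. Divide the leaves into classes $C_1,\ldots,C_k$, two leaves being in the same class when their entry exceeds $q_*$. Then $k\geq2$.

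If $\{q_\pi=q_*\}$ is a single point $a$, both trees split into these classes at height $a$. The claim then follows from (\ref{prod}) and the induction hypothesis.

If this set is an interval, choose rational $a<b$ in its interior such that $(a,b)$ contains all the heights of $T$ and $T'$ that lie in the interval. Then $P_t^T$ is the conditional expectation given $\FF_t$ of the product of the variables $P_b^{T|_{C_i}}$, each evaluated on its own branch. All branches share $\FF_a$, so Lemma \ref{LemFlat} gives
\[
\Bigl\|P_t^T-\e\Bigl[\prod_{i\leq k}P_a^{T|_{C_i}}\Big|\FF_t\Bigr]\Bigr\|_2\to0 .
\]
The same holds for $T'$, and the induction hypothesis at time $a$ completes the proof.
\end{proof}

\section{Concavity of the one-spin free energy}\label{SecConc}

A \emph{field} is a pair of admissible variables $f(-1),f(+1)$ on a cascade. We call it \emph{symmetric} if $f(x)=\tilde f(Jx)$ for a field $\tilde f$ and an independent fair sign $J$ revealed at time $0$. For $\pi\in\M$ with spin $s$ on a cascade independent of $f$, let
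\[
[f,\pi]=\Lambda(f(s)).
\]
Given symmetric fields $f_1,\ldots,f_M$ and $\mu\in[0,\infty)^M$, let $B_\mu$ be the sum over $a\leq M$ of $\Poi(\mu_a)$ independent copies of $f_a$, with the Poisson numbers revealed at time $0$. Put $\psi(\mu)=\Lambda(B_\mu(\eps))$, where $\eps$ is a fair sign revealed at time $1$. Define
\begin{equation}\label{S}
\Ent(\pi)=\log2+\sup\Bigl(\psi(\mu)-\sum_{a\leq M}\mu_a[f_a,\pi]\Bigr),
\end{equation}
where the supremum is over all finite lists of symmetric fields and all $\mu$. This quantity does not depend on the model, and it may be infinite.

\begin{lemma}\label{LemConc}
For any symmetric fields $f_1,\ldots,f_M$, the function $\psi$ is concave.
\end{lemma}

\begin{proof}
Fix $\nu\in\mathbb{R}^M$, and set $f_0=0$ and $\nu_0=-\sum_{a\geq1}\nu_a$. Let $g_a$ be the sum of $B_{\mu/2}$ and an independent copy of $f_a$, and let $g_b'$ be an independent copy of $g_b$. The field $B_\mu$ is a sum of two independent copies of $B_{\mu/2}$. So differentiating the Poisson weights twice gives
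\begin{equation}\label{hess}
\sum_{a,b\geq1}\nu_a\nu_b\,\partial_a\partial_b\psi(\mu)=\sum_{a,b\geq0}\nu_a\nu_b\,\Lambda\bigl(g_a(\eps)+g'_b(\eps)\bigr).
\end{equation}

Let $\zeta<1$ be such that none of these fields reveals anything in $(\zeta,1)$. Define $G_a$ and $x_a$ by
\[
\e[\exp g_a(\pm1)|\FF_\zeta]=e^{G_a}(1\pm x_a).
\]
Then $\Lambda_\zeta(g_a(\eps)+g_b'(\eps))=G_a+G_b'+\log(1+x_ax_b')$. The tilt by $G_a+G_b'$ is a product. Therefore (\ref{chain}) and (\ref{log}) give
\[
\Lambda\bigl(g_a(\eps)+g'_b(\eps)\bigr)=\Lambda(G_a)+\Lambda(G_b)+\sum_{n\geq1}\frac{(-1)^{n+1}}{n}\int r_a(T)r_b(T)\,\m_n(dT),
\]
where $r_a(T)=\e_T^{G_a}x_a^1\cdots x_a^n$. To justify taking expectations term by term, let $Y$ be an integrable $\FF_0$-measurable bound for $|g_a|$. Then $|x_a|\leq\tanh Y$, and the series is dominated by $-\log(1-\tanh Y)\leq2Y$.

Reversing all the signs $J$ in $g_a$ preserves $G_a$ and changes $x_a$ to $-x_a$. Hence $r_a(T)=0$ when $n$ is odd. Since $\sum_{a\geq0}\nu_a=0$, the right side of (\ref{hess}) equals
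\[
-\sum_{n\text{ even}}\frac1n\int\Bigl(\sum_{a\geq0}\nu_ar_a(T)\Bigr)^2\m_n(dT)\leq0 .\qedhere
\]
\end{proof}

\begin{lemma}\label{LemST}
If $\theta$ is sign-symmetric and $\pi\in\M$ then $\Ent(\TT\pi)+\lambda\Phi(\TT\pi)=\PP(\pi)+\lambda\DD(\pi)$.
\end{lemma}

\begin{proof}
By sign symmetry, $f(x)=\theta(s_1,\ldots,s_{K-1},x)$ can be realized as a symmetric field, where the $s_j$ are independent copies of $\pi$. We may assume that each list in (\ref{S}) starts with this field. At $\mu^*=(\lambda K,0,\ldots,0)$, the field $B_{\mu^*}$ is the field $A$ in (\ref{A}). By (\ref{chain}),
\[
\partial_a\psi(\mu^*)=\Lambda\bigl(A(\eps)+f_a(\eps)\bigr)-\Lambda\bigl(A(\eps)\bigr)=[f_a,\TT\pi]\qquad\text{for all }a\leq M .
\]
By Lemma \ref{LemConc}, the supremum defining $\Ent(\TT\pi)$ is attained at $\mu^*$. Thus
\[
\Ent(\TT\pi)=\log2+\Lambda\bigl(A(\eps)\bigr)-\lambda K\Phi(\pi,\ldots,\pi,\TT\pi),
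\]
and the claim follows from the definitions of $\PP$ and $\DD$.
\end{proof}

\section{The upper bound}\label{SecUp}

\begin{theorem}\label{ThUp}
If $\theta$ is sign-symmetric and $\pi\in\M$ has rational times then
\[
\limsup_{N\to\infty}F_N\leq\Ent(\pi)+\lambda\Phi(\pi).
\]
\end{theorem}

\begin{proof}
We may assume that $\Ent(\pi)<\infty$. Replacing $\theta$ by $\theta\,\I(\|\theta\|_\infty\leq\Theta)$ changes each side by at most $\lambda\e\|\theta\|_\infty\I(\|\theta\|_\infty>\Theta)$. So we may also assume that $\|\theta\|_\infty\leq\Theta$ for a constant $\Theta$. Fix $\delta>0$.

\emph{Step 1: a finite list of fields.} For $\rho\in\M$, define a field $f_\rho$ as follows. At time $0$, choose $\theta$ and a uniform $p\in\{1,\ldots,K\}$. Fill the arguments of $\theta$ before the $p$th with independent copies of $\pi$ and those after it with independent copies of $\rho$, and leave the $p$th argument free. This field is bounded by $\Theta$ and can be realized as a symmetric field. A telescoping sum gives
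\[
\Phi(\rho)-\Phi(\pi)=K\bigl([f_\rho,\rho]-[f_\rho,\pi]\bigr).
\]
Parameters with rational times are dense in $\M$, since moving the times slightly changes $\Law_T$ only on a set of trees of small measure. Also, $\M$ is totally bounded and $\Phi$ is uniformly continuous. So we can select finitely many of these fields, $f_1,\ldots,f_M$, with rational times, such that
\begin{equation}\label{net}
\Phi(\rho)\leq\Phi(\pi)+K\max_{a\leq M}\bigl([f_a,\rho]-y_a\bigr)+\delta
\quad\text{for all }\rho\in\M,\qquad y_a:=[f_a,\pi].
\end{equation}
Choose a rational $\gamma>0$ that is smaller than all positive times of these fields and satisfies $\gamma\Theta^2\leq\delta$. We only consider those $L$ for which $\gamma$ and all these times are multiples of $1/L$.

\emph{Step 2: the interpolation.} For each $a\leq M$, take independent copies $(f_{a,l})_{l\geq1}$ of $f_a$ and uniform sites $(i_{a,l})_{l\geq1}$. The sites, and the variables that the copies would reveal at time $0$, are now revealed at time $\gamma$. At time $\gamma$ we also reveal an independent vector $\mathbf n\in\{0,1,\ldots\}^M$ with the geometric law
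\[
p(n)=p(0)e^{-\gamma\delta|n|},\qquad|n|=n_1+\cdots+n_M .
\]
Let $\sigma$ be uniform on $\{-1,+1\}^N$ and revealed at time $1$, and put
\[
U_n=\sum_{a\leq M}\sum_{l\leq n_a}\bigl(f_{a,l}(\sigma_{i_{a,l}})-y_a\bigr).
\]
For $x\in[0,\lambda]$, let $H^x$ be the Hamiltonian with connectivity $x$, revealed at time $0$. Define
\[
\varphi(x)=\Lambda\bigl(U_{\mathbf n}+H^x(\sigma)+W_L(\sigma)\bigr).
\]
The variable $U_{\mathbf n}$ is bounded given $\FF_\gamma$. The next step shows that the recursion (\ref{rec}) also stays finite at time $\gamma$.

\emph{Step 3: the endpoints.} For fixed $n$, the variable $\Lambda_\gamma(U_n)$ is a function of $|n|$ independent variables, and each of them can change it by at most $2\Theta$. The exponential form of the bounded differences inequality \cite{McD} gives
\[
\frac1\gamma\log\e\exp\gamma\Lambda_\gamma(U_n)\leq\e\Lambda_\gamma(U_n)+\frac{\gamma\Theta^2|n|}{2}.
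\]
Replacing the $n_a$ copies of $f_a$ by $\Poi(n_a)$ copies changes $\e\Lambda_\gamma(U_n)$ by at most $\Theta\sqrt{n_a}$. After this replacement, the $N$ sites carry independent copies of $B_{n/N}$. By (\ref{S}),
\[
\e\Lambda_\gamma(U_n)\leq N\psi(n/N)-\sum_an_ay_a+\Theta\sum_a\sqrt{n_a}
\leq N(\Ent(\pi)-\log2)+\Theta\sum_a\sqrt{n_a}.
\]
Since $\gamma\Theta^2\leq\delta$, it follows that
\[
\Lambda(U_{\mathbf n})\leq N(\Ent(\pi)-\log2)+\frac1\gamma\log\sum_n\exp\gamma\Bigl(-\frac{\delta|n|}2+\Theta\sum_a\sqrt{n_a}\Bigr),
\]
and the series converges. As $H^x$ and $W_L$ are admissible, $\varphi$ is finite. Removing $W_L$ changes $\varphi$ by at most $c_L$. For a lower bound at $x=\lambda$, we keep only the term $\mathbf n=0$. Altogether,
\begin{equation}\label{ends}
\varphi(0)\leq N(\Ent(\pi)-\log2)+C,\qquad\varphi(\lambda)\geq N(F_N-\log2)-C,
\end{equation}
where $C$ does not depend on $N$.

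\emph{Step 4: the gain from additional fields.} Fix $x$. The tilt by $U_{\mathbf n}+H^x+W_L$ is the perturbed version of a system of depth $L$. We denote its expectation and probability by $\e^*$ and $\p^*$, and we let $\pi_\gamma$ be its random order parameter from Theorem \ref{ThFac}. The error terms $o(1)$ below are uniform in $N$ and $x$.

Let $X_n=\Lambda_\gamma(U_n+H^x+W_L)$, and let $\mathcal G$ be generated by the variables revealed before time $\gamma$. Fix $a\leq M$ and $k\geq1$, and let $e_a$ be the $a$th coordinate vector. By (\ref{tilt}) and the relation $p(n)=e^{\gamma\delta k}p(n+ke_a)$,
\begin{equation}\label{shift}
\e^*\bigl[\exp\gamma(X_{\mathbf n+ke_a}-X_{\mathbf n})\,\big|\,\mathcal G\bigr]
=\frac{\sum_np(n)\,\e[\exp\gamma X_{n+ke_a}|\mathcal G]}{\sum_np(n)\,\e[\exp\gamma X_n|\mathcal G]}
\leq e^{\gamma\delta k}.
\end{equation}
By (\ref{chain}), $X_{\mathbf n+ke_a}-X_{\mathbf n}+ky_a$ is the value of $\Lambda_\gamma$, in the tilted cascade, on the sum of the first $k$ unused terms $f_{a,l}(\sigma_{i_{a,l}})$. Given $\mathbf n$, the unused copies and their sites are not affected by the tilt and are independent of everything else. If we average this value over the variables that they reveal at time $\gamma$, we obtain
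\[
Y_a=\Lambda\Bigl(\sum_{l\leq k}f'_{a,l}(\sigma_{I_l})\Bigr).
\]
This is computed in the tilted system conditioned on $\FF_\gamma$, with fresh copies $f'_{a,l}$ of $f_a$ and fresh sites. Jensen's inequality and (\ref{shift}) give $\e^*\exp\gamma(Y_a-ky_a)\leq e^{\gamma\delta k}$. Therefore
\[
\p^*\bigl(Y_a>k(y_a+2\delta)\bigr)\leq e^{-\gamma\delta k}.
\]
On the other hand, Theorem \ref{ThFac}, Lemma \ref{LemC} and the additivity of $\Lambda$ over independent cascades give $\e^*|Y_a-k[f_a,\pi_\gamma]|=o(1)$. Since $|[f_a,\pi_\gamma]-y_a|\leq2\Theta$,
\begin{equation}\label{control}
\e^*\max_{a\leq M}\bigl([f_a,\pi_\gamma]-y_a\bigr)\leq3\delta+2\Theta Me^{-\gamma\delta k}+o(1)\leq4\delta,
\end{equation}
if we take first $k$ and then $L$ large enough.

\emph{Step 5: the gain from an additional clause.} Let $V=\theta(\sigma_{I_1},\ldots,\sigma_{I_K})$ be a fresh clause, and let $\Lambda^*$ refer to the tilted cascade of Step 4. Differentiating the Poisson weights and using (\ref{chain}), we get $\varphi'(x)=N\Lambda^*(V)$. Apply Jensen's inequality in (\ref{rec}) at the times up to $\gamma$, and then Hoeffding's lemma. This gives
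\[
\Lambda^*(V)\leq\frac1\gamma\log\e^*\exp\gamma\Lambda^*_\gamma(V)\leq\e^*\Lambda^*_\gamma(V)+\frac{\gamma\Theta^2}2 .
\]
By Theorem \ref{ThFac} and Lemma \ref{LemC}, $\e^*\Lambda_\gamma^*(V)=\e^*\Phi(\pi_\gamma)+o(1)$. In view of (\ref{net}) and (\ref{control}), we can fix $L$, independently of $N$ and $x$, so that
\[
\varphi'(x)\leq N\bigl(\Phi(\pi)+(4K+2)\delta\bigr).
\]
Integrating over $x\in[0,\lambda]$ and using (\ref{ends}), we obtain
\[
F_N\leq\Ent(\pi)+\lambda\Phi(\pi)+\lambda(4K+2)\delta+\frac{2C}N .
\]
Let $N\to\infty$ and then $\delta\to0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{ThFE}]
If $\pi\in\M$ has rational times then so does $\TT\pi$. Theorem \ref{ThUp} applied to $\TT\pi$, together with Lemma \ref{LemST}, gives $\limsup F_N\leq\PP(\pi)+\lambda\DD(\pi)$. The function $\PP+\lambda\DD$ is continuous on $\Mb$, so its infimum is the same over such $\pi$, over $\M$ and over $\Mb$. It equals $\PP$ on the set of solutions of (\ref{fix}), which is compact and, by Lemma \ref{LemLow}, nonempty. Therefore
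\[
\limsup_{N\to\infty}F_N\leq\inf_{\pi\in\M}\bigl(\PP(\pi)+\lambda\DD(\pi)\bigr)
\leq\min_{\TT\pi=\pi}\PP(\pi)\leq\liminf_{N\to\infty}F_N ,
\]
where the last inequality is Lemma \ref{LemLow}.
\end{proof}

\end{document}
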